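\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\newcommand{\F}{\mathbb{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{conjecture}{Conjecture}

\begin{document}
\title{Ideals with zero cube in the group rings of groups of bounded exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Petrov conjectured that the group algebra of a finite group $G$ of exponent $N$, over a
suitable field, contains a subspace $X$ with $X^3=0$ and $\codim X\leqslant |G|^\lambda$,
where $\lambda<1$ depends only on $N$. We prove this conjecture, with $X$ a two-sided
ideal of $\F_p[G]$ for a prime $p$ dividing $N$. Hence multiplicative matchings in $G$ have
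size at most $|G|^\lambda$. For a $p$-group $P$ of any exponent and of sectional rank $r$
we show that the least possible codimension lies between $\exp(-O(r\log 2r))|P|$ and
$\exp(-r/36)|P|$. We also prove that $|P|\leqslant p^{3qr}$ if $P$ has exponent $q$, which
answers Pyber's question on large abelian sections for $p$-groups of bounded exponent.
\end{abstract}

All groups below are finite, and $\log$ is the natural logarithm. Denote by $t_p(G)$ the
least codimension of a two-sided ideal $X\subset \F_p[G]$ with $X^3=0$. For a $p$-group $P$
let $d(P)$ be the minimal number of generators and $\rk P=\max_{H\leqslant P}d(H)$. This
\emph{rank} is also the largest dimension of an elementary abelian section of $P$. The
largest normal $p$-subgroup of $G$ is denoted by $O_p(G)$.

After Ernie Croot, Vsevolod Lev and Peter Pach \cite{CLP} and Jordan Ellenberg and Dion
Gijswijt \cite{EG} had obtained exponential bounds for progression-free sets, Fedor Petrov
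\cite{P} derived such bounds from one property of a group ring: the presence of a
subspace of small codimension with zero cube. He found these subspaces for abelian
$p$-groups, Heisenberg groups and unitriangular groups, and conjectured that codimension
$|G|^\lambda$, $\lambda=\lambda(N)<1$, is possible in every group of exponent $N$. (The
other conjecture of \cite{P}, on the tightness of the method, was disproved by Kevin Pratt
\cite{Pr}.)

Two earlier results come closest. Will Sawin \cite{Saw} obtained a power saving for
matchings in the powers of a fixed group, and an exponential saving in $n$ for groups
containing the $n$-th power of a fixed simple group as a normal subgroup. Jonah Blasiak,
Thomas Church, Henry Cohn, Joshua Grochow and Chris Umans \cite{BCCGU} treated nilpotent
groups of bounded exponent under an additional assumption on the Jennings series (``bounded
variance'' or ``linear expectation''), and posed the solvable case as an open problem. As
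far as we know, Petrov's conjecture has remained open even for $p$-groups.

We prove it for all groups (Theorem \ref{main}). The proof has two new ingredients. The
first is the inequality
$$
t_p(G)\leqslant \exp\left(-\rk O_p(G)/36\right)|G|,
$$
valid with no restriction on the exponent (Theorem \ref{upper}). For $p$-groups it is sharp
up to a logarithmic factor in the argument of $\exp$ (Theorem \ref{lower}). The second is the
bound $\log_p|P|\leqslant 3q\rk P$ for a $p$-group of exponent $q$ (Theorem \ref{order}).
The theory of powerful groups \cite{DDMS} gives here only a bound of order $r\log r$,
$r=\rk P$, which is not enough for a power saving. The classification of finite simple
groups is used only for non-solvable $G$. We do not find the best dependence of $\lambda$ on
$N$; what is missing is explained in the last section.

\section{Example: groups of class two}

Let $R$ be a finite-dimensional unital algebra over a finite field $\F$. Suppose that real
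\emph{weights} $w_1,\dots,w_n$ are attached to the elements of a basis $b_1,\dots,b_n$ of
$R$. Call this weighted basis \emph{admissible} if
$$
b_ib_jb_k=0\quad\text{whenever}\quad w_i+w_j+w_k>0,
$$
and call $\sum_i \exp(-w_i)$ its \emph{price}. The vectors of positive weight then span a
subspace with zero cube, whose codimension is at most the price. Denote by $\pi(R)$ the
infimum of the prices of admissible bases. Taking unions of bases, and tensor products of
bases with the weights added, we get
\begin{equation}\label{sumprod}
\pi(R\oplus R')\leqslant \pi(R)+\pi(R'),\qquad \pi(R\otimes R')\leqslant \pi(R)\pi(R').
\end{equation}

The following computation is of the kind made in \cite{P,BCCGU}. It is the only one for
$p$-groups that our upper bounds need.

\begin{lemma}\label{classtwo}
Let $K$ be a $p$-group whose Frattini subgroup $\Phi(K)$ is central and elementary abelian.
If $p$ is odd, assume also that $g^p=1$ for all $g\in K$. Then
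$\pi(\F[K])\leqslant \exp(-d(K)/18)|K|$ for any finite field $\F$ of characteristic $p$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_d$ generate $K$, where $d=d(K)$, and let $g_{d+1},\dots,g_n$ be a basis of
$\Phi(K)$. Put $\delta_i=1$ for $i\leqslant d$ and $\delta_i=2$ for $i>d$. By our
assumptions the Jennings series of $K$ is $K\geqslant \Phi(K)\geqslant 1$. So Jennings'
theorem \cite{Je} says that the monomials $\prod_i(g_i-1)^{a_i}$, $0\leqslant a_i\leqslant p-1$,
of degree $\sum\delta_ia_i\geqslant s$ form a basis of the $s$-th power of the augmentation
ideal. In particular, a product of monomials vanishes if their total degree exceeds
$(p-1)\sum\delta_i$. Thus the weights
$$
\frac23\sum_i\delta_i\left(\frac{a_i}{p-1}-\frac13\right)
$$
are admissible. Their price is $|K|f(2/3)^df(4/3)^{n-d}$, where
$f(\theta)=\mathbb{E}\exp(-\theta(\xi-1/3))$ and $\xi$ is uniform on
$\{0,\frac1{p-1},\dots,1\}$. Since $\xi\in[0,1]$ has mean $1/2$, Hoeffding's lemma
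\cite{Ho} gives $f(\theta)\leqslant\exp(-\theta/6+\theta^2/8)$. Hence
$f(2/3)\leqslant\exp(-1/18)$ and $f(4/3)\leqslant1$.
\end{proof}

\section{Linear algebraic lemmata}

A weighted basis defines a filtration: $R^{\geqslant s}$ is the span of the basis vectors
of weight at least $s$. The price depends only on this filtration. So does admissibility,
which means that $R^{\geqslant a}R^{\geqslant b}R^{\geqslant c}=0$ for $a+b+c>0$. The next
lemma uses the convexity argument known from Kempf's theory of optimal destabilizing flags
\cite{Ke}.

\begin{lemma}\label{unique}
The infimum $\pi(R)$ is attained, and all admissible bases of price $\pi(R)$ define the same
filtration.
\end{lemma}

\begin{proof}
Zero weights are admissible, so it suffices to consider prices at most $n=\dim R$. Then all
$w_i\geqslant-\log n$. As $b_i\cdot1\cdot1\ne0$, there are $j,k$ with $b_ib_jb_k\neq0$, whence
$w_i\leqslant 2\log n$. The field is finite, so there are finitely many bases, and for each of
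them admissibility is a closed condition on the weights. By compactness the infimum is
attained.

Take two optimal filtrations. Any two flags in a vector space have a common adapted basis,
so both filtrations come from one basis $(b_i)$, with weights $w$ and $w'$. If
$b_ib_jb_k\ne0$, then $w_i+w_j+w_k\leqslant0$ and $w'_i+w'_j+w'_k\leqslant0$. Therefore
$(w+w')/2$ is admissible. By strict convexity of the exponential, its price is less than
$\pi(R)$ unless $w=w'$.
\end{proof}

The second lemma is where a bound on the exponent will enter. For $k=2$ it is close to
Thompson's replacement argument \cite{Th}, and to the theorem of Halasi, Podoski, Pyber and
Szab\'o \cite{HPPS} that a commutative algebra of $m\times m$ matrices contains a subalgebra
with zero multiplication of codimension at most $m$.

\begin{lemma}\label{chain}
Let $k\geqslant1$, let $E,M_0,\dots,M_k$ be finite-dimensional spaces over a field, and let
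bilinear maps $E\times M_i\to M_{i-1}$, $(x,v)\mapsto xv$, be given for $1\leqslant i\leqslant k$.
Let $S\subset M_k$ be a subspace such that
\begin{equation}\label{sym}
\sum_{\sigma}x_{\sigma(1)}\cdots x_{\sigma(k)}v=0\quad\text{for all }x_1,\dots,x_k\in E,\ v\in S,
\end{equation}
where $\sigma$ runs over the permutations of $\{1,\dots,k\}$. Then there are subspaces
$E'\subset E$ and $T_i\subset M_i$ such that $T_0=0$, $T_k=S$, $E'T_i\subset T_{i-1}$ for
$1\leqslant i\leqslant k$, and
$$
\codim E'\leqslant\dim T_1+\dots+\dim T_{k-1}.
$$
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=1$ the assumption is $ES=0$, and $E'=E$ works.

Let $k\geqslant2$. Consider the tuples $(E',T_0,\dots,T_{k-1})$ which satisfy all the
requirements not involving $T_k$. One of them is $(E,0,\dots,0)$. Choose such a tuple with
the largest $\sum\dim T_i$. It suffices to prove that $E'S\subset T_{k-1}$.

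Suppose that $E'v\not\subset T_{k-1}$ for some $v\in S$. The space $E'$ acts on the quotients
$\bar M_i=M_i/T_i$, $i\leqslant k-1$. Let $\bar S\ne0$ be the image of $E'v$ in $\bar M_{k-1}$,
and put
$$
E''=\{x\in E':xv\in T_{k-1}\},\qquad\text{so that}\quad\dim E'/E''=\dim\bar S.
$$
Substitute $x_1,\dots,x_{k-1}\in E''$ and $x_k\in E'$ in \eqref{sym}. If $\sigma(k)\ne k$, then
$x_{\sigma(k)}v\in T_{k-1}$, and the other $k-1$ factors send this vector into $T_0=0$. The
summands with $\sigma(k)=k$ form the sum \eqref{sym} of degree $k-1$ for the vector $x_kv$.
Hence the induction hypothesis applies to $E''$, the spaces $\bar M_0,\dots,\bar M_{k-1}$ and
the subspace $\bar S$.

It gives $E'''\subset E''$ and $\bar T_i\subset\bar M_i$ with $\bar T_0=0$,
$\bar T_{k-1}=\bar S$. Let $T_i^*$ be the preimage of $\bar T_i$ in $M_i$. Then $T^*_0=0$,
$E'''T^*_i\subset T^*_{i-1}$, and
$$
\dim E/E'''\leqslant\sum_{i=1}^{k-1}\dim T_i+\dim\bar S+\sum_{i=1}^{k-2}\dim\bar T_i
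=\sum_{i=1}^{k-1}\dim T_i^*.
$$
Since $\bar S\neq0$, this contradicts the choice of our tuple.
\end{proof}

\section{Group rings and subnormal subgroups}

An invariant subspace with zero cube can be carried from a normal subgroup to the whole
group; this idea is due to Umans and Sawin, see \cite{Saw} and also \cite[Lemma 3.21]{BCCGU}.
In general it cannot be repeated, since the new subspace need not be invariant in the next
group of a chain. Lemma \ref{unique} restores the invariance at every step at no cost.

\begin{lemma}\label{subnormal}
Let $H$ be a subnormal subgroup of $G$, and $\F$ a finite field of characteristic $p$. Then
$$
\frac{t_p(G)}{|G|}\leqslant\frac{\pi(\F[G])}{|G|}\leqslant\frac{\pi(\F[H])}{|H|}.
$$
\end{lemma}

\begin{proof}
For the second inequality we may assume that $H$ is normal. Take an optimal weighted basis
$(b_i,w_i)$ of $\F[H]$. By Lemma \ref{unique} its filtration is invariant under conjugation
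by $G$. The elements $b_ig$, where $g$ runs over coset representatives of $H$, form a basis of
$\F[G]$. Give $b_ig$ the weight $w_i$. We have
$$
b_ig\cdot b_jg'\cdot b_kg''=b_i\cdot gb_jg^{-1}\cdot(gg')b_k(gg')^{-1}\cdot gg'g'',
$$
and by the invariance this is zero if $w_i+w_j+w_k>0$. So the new basis is admissible, and
its price is $|G:H|\,\pi(\F[H])$.

For the first inequality let $X$ be spanned by the vectors of positive weight in an optimal
basis of $\F[G]$. Then $X^3=0$ and $\codim X\leqslant\pi(\F[G])$. By Lemma \ref{unique}, $X$ is
invariant under conjugation by $G$, and under the Galois group of $\F/\F_p$ acting on the
coefficients. Hence $Y=X\cdot\F[G]$ is a two-sided ideal containing $X$, and
$Y^3=X^3\cdot\F[G]=0$. Being Galois invariant, $Y$ is spanned over $\F$ by the ideal
$Y\cap\F_p[G]$, which has the same codimension in $\F_p[G]$.
\end{proof}

\section{Arbitrary $p$-groups}

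All subgroups of a $p$-group are subnormal, so it is enough to find one subgroup to which
Lemma \ref{classtwo} applies. This is done by a known argument going back to Thompson
\cite{Th}; see Gonz\'alez-S\'anchez and Klopsch \cite{GK}. We include it for completeness.
Here $[x,y]=x^{-1}y^{-1}xy$, $H'=[H,H]$, and $H^m$ is the subgroup generated by $m$-th powers.

\begin{lemma}\label{thompson}
Let $P$ be a $p$-group of rank $r$. Then $P$ has a subgroup $K$ which satisfies the
assumptions of Lemma \ref{classtwo} and has $d(K)\geqslant r/2$. If $p$ is odd, $P$ also has a
subgroup $\Omega$ of class at most $2$ with $\Omega^p=1$ and $|\Omega|\geqslant p^r$.
\end{lemma}

\begin{proof}
Put $m=p$ for odd $p$, $m=4$ for $p=2$, and $\nu(H)=|H:H'H^m|$. Choose a minimal subgroup
$H\leqslant P$ with $\nu(H)\geqslant p^r$. The subgroup $H_0=\{x\in H:x^m\in H'\}$ satisfies
$\nu(H_0)\geqslant|H_0:H'|=\nu(H)$. Therefore $H_0=H$, that is, $H^m\leqslant H'$.

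We claim that $H$ has class at most 2. Otherwise factor out a normal subgroup of $H$ having
index $p$ in $[H',H]$. This preserves $\nu(H)$ and the minimality, so we may assume that
$[H',H]$ has order $p$ and is central. Commutation is then a bimultiplicative pairing
$H'\times H\to[H',H]$ with kernels $Z_0=H'\cap Z(H)$ and $C=C_H(H')$. Thus
$|H:C|=|H':Z_0|>1$. The three subgroups lemma gives $C'\leqslant Z_0$. For $x\in C$ and
$y\in H$ we have
$$
1=[x,y^m]=[x,y]^m[[x,y],y]^{\binom m2}=[x,y]^m=[x^m,y],
$$
because $y^m\in H'$, $p$ divides $\binom m2$, and $x$ commutes with $[x,y]$. So also
$C^m\leqslant Z_0$, and $\nu(C)\geqslant|C:Z_0|=|H:H'|=\nu(H)$. This contradicts the minimality
of $H$.

Let $p$ be odd. Then $[x,y]^p=[x^p,y]=1$ in $H$, so $x\mapsto x^p$ is a homomorphism $H\to H'$.
Its kernel $\Omega$ has order at least $|H:H'|\geqslant p^r$. Since
$d(\Omega)+d(\Omega')=\log_p|\Omega|$, one of the groups $\Omega$, $\Omega'$ can be taken for $K$.

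Let $p=2$. The group $H/H'$ has order at least $2^r$ and exponent at most 4, so
$d(H)\geqslant r/2$. Take a minimal $K\leqslant H$ with $d(K)\geqslant r/2$. The first paragraph,
with 2 in place of $m$, shows that $K^2\leqslant K'$. Hence $\Phi(K)=K'$ is central, and it is
elementary abelian because $[x,y]^2=[x^2,y]=1$.
\end{proof}

Combining Lemmas \ref{classtwo}, \ref{subnormal} and \ref{thompson}, we obtain

\begin{theorem}\label{upper}
For every group $G$ and every prime $p$,
$$
t_p(G)\leqslant\exp\left(-\rk O_p(G)/36\right)|G|.
$$
\end{theorem}

The Heisenberg and unitriangular groups over $\F_p$ have rank at least $\frac12\log_p|G|$, so
this contains \cite[Theorem 6]{P}. The next theorem shows that rank is the right parameter.
In particular, $t_p(P)/|P|$ tends to zero along a sequence of $p$-groups exactly when the
rank tends to infinity.

\begin{theorem}\label{lower}
Let $P$ be a $p$-group of rank $r\geqslant1$, and $\F$ a field of characteristic $p$. Any
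subspace $X\subset\F[P]$ with $X^3=0$ satisfies
$$
\codim X\geqslant3^{-r(\lceil\log_2r\rceil+2)}|P|.
$$
\end{theorem}

\begin{proof}
By \cite[Theorem 2.13]{DDMS}, $P$ has a normal subgroup $H$ of index at most
$p^{r(\lceil\log_2r\rceil+1)}$ which is powerful: $H'\leqslant H^p$ for odd $p$, and
$H'\leqslant H^4$ for $p=2$. In particular $\Phi(H)=H^p$. Choose a series of normal subgroups
of $P$ with factors of order $p$,
$$
P=P_1>P_2>\dots>P_{D+1}=\Phi(H),\qquad P_{\ell+1}=H.
$$
Here $D\leqslant r(\lceil\log_2r\rceil+2)$. Pick $g_i\in P_i\setminus P_{i+1}$. Then
$g_{\ell+1},\dots,g_D$ generate $H$, and $g_1,\dots,g_D$ generate $P$. Put $W=2^{D+1}$,
$w_i=2^i$ for $i\leqslant\ell$, and $w_i=W+2^i$ for $\ell<i\leqslant D+1$.

Give $x_i=g_i-1$ the degree $w_i$, and let $R_s\subset R=\F[P]$ be the span of all words in
$x_1,\dots,x_D$ of degree at least $s$. Then $R_0=R$, $R_sR_t\subset R_{s+t}$, and $R_s=0$ for
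large $s$. The sets $G_s=\{g\in P:g-1\in R_s\}$ are subgroups, and $G_s^p\leqslant G_{ps}$.
From $H\leqslant G_W$ we get $\Phi(H)\leqslant G_{2W}$ and $H'\leqslant G_{3W}$. As $w_{D+1}=2W$, it
follows that $P_j\leqslant G_{w_j}$ for all $j$.

Let $i<j\leqslant D$. If $i\leqslant\ell$, then $[g_i,g_j]\in P_{j+1}$ and $w_{j+1}>w_i+w_j$. If
$i>\ell$, then $[g_i,g_j]\in H'$ and $3W>w_i+w_j$. In both cases
$$
x_ix_j-x_jx_i=g_jg_i([g_i,g_j]-1)\in R_{w_i+w_j+1}.
$$
So the associated graded algebra $\gr R$ is a quotient of the polynomial ring
$\F[y_1,\dots,y_D]$. The subspace $\gr X$ has the same dimension as $X$ and has zero cube. Let
$J$ be the preimage in the polynomial ring of the ideal generated by $\gr X$. Then
$\codim J\leqslant\codim X$ and $\codim J^3\geqslant|P|$.

Fix a monomial order. If $\prod y_i^{a_i}$ is not a leading monomial of an element of $J^3$,
then $\prod y_i^{\lfloor a_i/3\rfloor}$ is not a leading monomial of an element of $J$. Hence
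$\codim J^3\leqslant3^D\codim J$.
\end{proof}

\section{$p$-groups of bounded exponent}

It remains to show that bounded exponent forces large rank. We first treat linear groups,
choosing an extremal subgroup in the manner of Chermak and Delgado \cite{CD}.

\begin{lemma}\label{linear}
Let $q$ be a power of $p$, let $V$ be a finite vector space over $\F_p$, and let
$P\leqslant GL(V)$ satisfy $g^q=1$ for all $g\in P$. Then $P$ has a subgroup $H$ of index at
most $|V|^q$ such that $(h_1-1)\cdots(h_q-1)=0$ for all $h_1,\dots,h_q\in H$.
\end{lemma}

\begin{proof}
For $H\leqslant P$ put $U_0(H)=0$ and
$U_{i+1}(H)=\{v\in V:(h-1)v\in U_i(H)\text{ for all }h\in H\}$. Since $H$ is a $p$-group, these
subspaces strictly increase until they reach $V$. Choose $H$ which maximizes
$$
\Psi(H)=\log_p|H|+\sum_{i=1}^q\dim U_i(H).
$$
The inequality $\Psi(H)\geqslant\Psi(P)\geqslant\log_p|P|$ gives the bound on the index. We have
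to prove that $U_q(H)=V$.

Suppose not. Write $U_i=U_i(H)$ and $M_i=U_{i+1}/U_i$; then $M_q\ne0$. For $h\in H$ the operator
$h-1$ induces linear maps $M_i\to M_{i-1}$, $1\leqslant i\leqslant q$. Because
$gh-1=(g-1)+(h-1)+(g-1)(h-1)$, this defines a homomorphism from $H$ to the additive group of
such collections of maps. Its image $E$ is a vector space over $\F_p$. Every $x\in E$
satisfies $x^qM_q=0$, since $(h-1)^q=h^q-1=0$. The identity
$$
\sum_\sigma x_{\sigma(1)}\cdots x_{\sigma(q)}
=\sum_{J\subset\{1,\dots,q\}}(-1)^{q-|J|}\Big(\sum_{j\in J}x_j\Big)^q
$$
shows that Lemma \ref{chain} applies with $k=q$ and $S=M_q$.

Let $H_1$ be the preimage of the resulting $E'$ in $H$, and let $\tilde T_i$ be the preimage
of $T_i$ in $U_{i+1}$. Then $\tilde T_0=0$ and $(h-1)\tilde T_i\subset\tilde T_{i-1}$ for
$h\in H_1$. Therefore $\tilde T_i\subset U_i(H_1)$, so that
$\dim U_i(H_1)\geqslant\dim U_i+\dim T_i$ for $1\leqslant i\leqslant q$. We get
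$$
\Psi(H_1)-\Psi(H)\geqslant-\codim E'+\sum_{i=1}^q\dim T_i\geqslant\dim M_q>0,
$$
a contradiction.
\end{proof}

\begin{theorem}\label{order}
Let $q=p^a$, $a\geqslant1$. If a $p$-group $P$ of rank $r$ satisfies $g^q=1$ for all $g\in P$,
then $|P|\leqslant p^{3qr}$.
\end{theorem}

\begin{proof}
Let $A$ be a maximal abelian normal subgroup of $P$, written additively. Then $C_P(A)=A$ and
$|A|\leqslant p^{ar}$. Put $K_i=C_P(A/p^iA)$, so that $K_a=A$. For $i\geqslant1$ the map
$g\mapsto g-1$ is a homomorphism from $K_i$ to $\mathrm{Hom}(A,p^iA/p^{i+1}A)$ with kernel
$K_{i+1}$. Hence $K_i/K_{i+1}$ is elementary abelian and has order at most $p^r$. It follows
that $|K_1|\leqslant p^{(2a-1)r}$.

The group $P/K_1$ acts faithfully on $V=A/pA$, and $\dim V\leqslant r$. Lemma \ref{linear} gives
a subgroup $H\leqslant P/K_1$ of index at most $p^{qr}$. The operators $h-1$, $h\in H$, span an
algebra $I$ with $I^q=0$. For $H_j=H\cap(1+I^{2^j})$ the quotient $H_j/H_{j+1}$ embeds in the
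additive group $I^{2^j}/I^{2^{j+1}}$, so it too has order at most $p^r$. Thus
$|H|\leqslant p^{r\lceil\log_2q\rceil}$, and altogether
$$
\log_p|P|\leqslant(2a-1+q+\lceil\log_2q\rceil)\,r\leqslant3qr.\qedhere
$$
\end{proof}

L\'aszl\'o Pyber \cite{Py} asked whether every $p$-group $P$ has an abelian section of order at
least $|P|^c$ with an absolute constant $c>0$; see also \cite{Sa1,Sa2}. Theorem \ref{order}
gives this with a constant depending on the exponent.

\begin{corollary}
A $p$-group $P$ of exponent $q$ has an elementary abelian section of order at least
$|P|^{1/(3q)}$, and $t_p(P)\leqslant|P|^{1-1/(108q\log p)}$.
\end{corollary}

\section{Arbitrary groups of bounded exponent}

Recall that the \emph{components} of $G$ are its subnormal quasisimple subgroups. Distinct
components commute, and an element which centralizes all components and the Fitting subgroup
$F$ lies in $F$ \cite[Chapter 9]{Is}. We also use the following results.

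\begin{enumerate}
\item[(a)] The nonabelian simple groups satisfying $g^N=1$ have order at most some $s=s(N)$.
This follows from the classification and \cite{Jo}.
\item[(b)] For every quasisimple group $L$ some prime divides $|L|$ but not $|Z(L)|$. Indeed,
$Z(L)$ is a quotient of the Schur multiplier of $S=L/Z(L)$. If the order of the multiplier has
no prime factor above 3, use Burnside's $p^aq^b$ theorem. Otherwise, by the tables in
\cite{At}, $S$ is a linear or unitary group whose characteristic does not divide this order.
\item[(c)] If $H\leqslant GL(V)$ is irreducible, $V$ is a finite space over $\F_p$, and the
nonabelian composition factors of $H$ have order at most $s$, then $|H|\leqslant|V|^c$ with
$c=c(s)$. This is the theorem of Babai, Cameron and P\'alfy \cite{BCP} for the primitive group
$V\rtimes H$. For solvable $H$ one may take $c=9/4$, by P\'alfy \cite{Pa} and Wolf \cite{Wo}.
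\end{enumerate}

The weights in the next proof follow Sawin \cite{Saw}, who considered direct powers. We need
central products.

\begin{lemma}\label{components}
Let $L_1,\dots,L_k$ be distinct components of $G$, and $S_i=L_i/Z(L_i)$. Suppose that
$|S_i|\leqslant s$ and that $p$ divides $|L_i|$ but not $|Z(L_i)|$, for all $i$. Then
$t_p(G)\leqslant\exp(-k/(10s))|G|$.
\end{lemma}

\begin{proof}
The subgroup $L=L_1\cdots L_k$ is subnormal. Its centre $C=Z(L_1)\cdots Z(L_k)$ has order
prime to $p$, and $L/C=S_1\times\dots\times S_k$. Let $\F$ be a finite field of characteristic $p$
which is a splitting field for $C$ and all $L_i$. Then $\F[L]$ is the direct sum of the
algebras $\F[L]\varepsilon_\chi$, where $\varepsilon_\chi$ are the idempotents of the characters
$\chi$ of $C$. Let $\chi_i$ be the restriction of $\chi$ to $Z(L_i)$, and
$R_i=\F[L_i]\varepsilon_{\chi_i}$; then $\dim R_i=|S_i|$. Multiplication maps
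$R_1\otimes\dots\otimes R_k$ onto $\F[L]\varepsilon_\chi$, and this is an isomorphism because the
dimensions agree. By \eqref{sumprod} and Lemma \ref{subnormal} it suffices to prove that
$\pi(R_i)\leqslant\dim R_i-1/10$.

Let $p^b>1$ be the $p$-part of $|S_i|$, and so of $|L_i|$. If $R_i$ were semisimple, its simple
modules would be projective over $\F[L_i]$ and would have dimensions divisible by $p^b$. Then
$p^{2b}$ would divide $\dim R_i=|S_i|$, which is false. So $R_i$ has an ideal $I\ne0$ with
$I^2=0$.

The coefficient of 1 in $xy$ is a non-degenerate symmetric associative form on $R_i$. Hence
$I^\perp$ is an ideal of codimension $\dim I$, with $I\subset I^\perp$ and
$II^\perp=I^\perp I=0$. Choose a basis adapted to the flag $I\subset I^\perp\subset R_i$, and give
its three parts the weights $2\theta$, $0$, $-\theta$, where $\theta=\log(5/4)$. In a triple of
positive total weight one vector lies in $I$ and another in $I^\perp$, so the product is zero.
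The price is $\dim R_i-(2-\frac{16}{25}-\frac54)\dim I\leqslant\dim R_i-\frac1{10}$.
\end{proof}

Now we can prove Petrov's conjecture.

\begin{theorem}\label{main}
For every $N\geqslant2$ there is $\lambda=\lambda(N)<1$ with the following property. If $g^N=1$
for all elements $g$ of a group $G$, then for some prime $p$ dividing $N$ the algebra
$\F_p[G]$ has a two-sided ideal $X$ with
$$
X^3=0,\qquad\codim X\leqslant|G|^\lambda.
$$
For solvable groups one may take $\lambda=1-1/(351N\log N)$.
\end{theorem}

\begin{proof}
Put $\mu=\max_{p\mid N}\log(|G|/t_p(G))$. We must bound $\log|G|$ by a multiple of $\mu$. Let $F$
be the Fitting subgroup, $L_1,\dots,L_k$ all the components, and $L$ their product. Theorem
\ref{upper} gives $\rk O_p(G)\leqslant36\mu$, so by Theorem \ref{order}
\begin{equation}\label{fitting}
\log|F|=\sum_{p\mid N}\log|O_p(G)|\leqslant108\mu N\sum_{p\mid N}\log p\leqslant108\mu N\log N.
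\end{equation}
Assign to each component a prime as in (b). By (a) and Lemma \ref{components} each prime is
used at most $10s\mu$ times, so
\begin{equation}\label{layer}
k\leqslant10sN\mu.
\end{equation}

Let $V_1,\dots,V_m$ be the factors of a chief series of $G$ between 1 and $F$. Let $K$ be the
kernel of the action of $G$ on all $V_j$ and on $L/Z(L)$. We check that $K\leqslant F$. Since $L$
is perfect, the three subgroups lemma shows that $K$ centralizes $L$. Hence
$C_K(F)\leqslant F$, and $C_K(F)$ lies in the hypercentre of $K$, because $K$ centralizes all
$V_j$. The group $K/C_K(F)$ stabilizes a normal series of $F$, so it is nilpotent. Therefore
the normal subgroup $K$ is nilpotent, as required.

By (c), the group induced by $G$ on $V_j$ has order at most $|V_j|^c$. The permutation group
induced on the $k$ simple factors of $L/Z(L)$ has order at most
$\prod_{p\mid N}p^k\leqslant N^k$, since the $p$-part of $k!$ is at most $p^k$. Each simple factor
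has at most $s!$ automorphisms. So
$$
\log|G|\leqslant(c+1)\log|F|+k\log(N\cdot s!),
$$
and \eqref{fitting}, \eqref{layer} finish the proof. For solvable $G$ we have $k=0$ and
$c=9/4$, which gives $\log|G|\leqslant351\mu N\log N$.
\end{proof}

\section{Matchings and progressions}

A \emph{multiplicative $k$-matching} is a family of $k$-tuples $(x_{1,a},\dots,x_{k,a})\in G^k$
such that $x_{1,a_1}\cdots x_{k,a_k}=1$ exactly when $a_1=\dots=a_k$. By \cite[Theorem 3]{P} its
size is at most $\sum\codim X_i$ for any subspaces of a group algebra of $G$ with
$X_1\cdots X_k=0$.

\begin{corollary}
Let $G$ have exponent dividing $N$, and let $k\geqslant3$. Every multiplicative $k$-matching in
$G$ has size at most $|G|^{\lambda}$, with $\lambda$ as in Theorem \ref{main}. The same bound
holds for a set $A\subset G$ in which an equation $g_1^{n_1}\cdots g_k^{n_k}=1$ with $\sum n_i=0$
has only the solutions $g_1=\dots=g_k$.
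\end{corollary}

\begin{proof}
Take $X_1=X_2=X_3=X$ and the whole algebra for the other $X_i$. This gives the bound
$3|G|^\lambda$. A matching of size $m$ produces a matching of size $m^n$ in the direct power
$G^n$, which has the same exponent, so $m\leqslant3^{1/n}|G|^\lambda$ for all $n$. Finally, the
tuples $(a^{n_1},\dots,a^{n_k})$, $a\in A$, form a matching.
\end{proof}

Likewise the slice rank of multiplication in $\F_p[G]$ is at most $3\codim X$ \cite{Saw}. So by
\cite[Corollary 2.11]{BCCGU}, constructions with the simultaneous triple product property in
groups of bounded exponent cannot prove that the exponent of matrix multiplication equals 2.
This removes both the nilpotency and the additional assumption in \cite{BCCGU}.

The method of \cite{P} does not apply to the progressions $x,xg,xg^2$. Luca Sabatini
\cite{Sa2} handles them by passing to a subgroup of class two and using Baer's trick. With
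Theorem \ref{order}, his argument gives a power saving.

\begin{corollary}
Let $G$ have odd exponent $N>1$, and let $A\subset G$ contain no triple $x,xg,xg^2$ with $g\ne1$.
Then $|A|\leqslant|G|^{1-1/(54N\log N)}$.
\end{corollary}

\begin{proof}
Let $r$ be the largest rank of a Sylow subgroup of $G$. Theorem \ref{order} gives
$\log|G|\leqslant3rN\log N$. Take in this Sylow subgroup the subgroup $\Omega$ from Lemma
\ref{thompson}, of order $p^n\geqslant p^r$. The operation $x+y=xy[y,x]^{1/2}$ turns $\Omega$ into
$\F_p^n$ \cite[Lemma 4.37]{Is}, and $x+xg^2=xg+xg$. Thus for every $y\in G$ the set
$y^{-1}A\cap\Omega$ is progression-free in $\F_p^n$. Its density is at most $\exp(-n/18)$, by
Lemma \ref{classtwo} and the argument of the previous corollary. Averaging over $y$ gives
$|A|\leqslant\exp(-r/18)|G|$.
\end{proof}

\section{Dependence on the exponent}

If $N$ is a power of $p$ and $G$ is the product of $n$ cyclic groups of order $N$, the proof of
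Theorem \ref{lower} with $H=G$ gives $t_p(G)\geqslant3^{-n}|G|$. So for solvable groups of prime
power exponent $N$ the best value of $1-\lambda$ lies between $1/(351N\log N)$ and
$\log3/\log N$. We expect that the second bound has the right order.

\begin{conjecture}
There is an absolute constant $c>0$ such that every solvable group $G$ of exponent $N>1$
satisfies $t_p(G)\leqslant|G|^{1-c/\log N}$ for some prime $p$ dividing $N$.
\end{conjecture}

We were not able to prove this. It would follow from a positive answer to Pyber's question in
full generality: the factor $3q$ in Theorem \ref{order} could then be replaced by $O(\log_pq)$,
and the right side of \eqref{fitting} by $O(\mu\log N)$.

\end{document}
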